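\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\cl}[1]{\mathcal{#1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\OMIN}{\operatorname{OMIN}}
\newcommand{\tm}{\mathsf{m}}

\title[Finite Representability in the Trace Class]{The $k$-minimal operator system structures and the isomorphic finite representability problem for the trace class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The failure of Connes' embedding problem gives a von Neumann algebra whose predual is not finitely representable in the trace class $S_1$ with constant one. We prove that there is a II$_1$ factor $M$ with separable predual for which no constant suffices. Consequently $M$ is not isomorphic, as a Banach space, to a quotient of $B(\cl H)$ or of any C$^*$-algebra with the QWEP. We also prove that dimension reduction fails in $S_1$ at every constant distortion: no computable function of $d$ bounds the size of the matrices needed to embed the $d$-dimensional subspaces, or the $d$-point subsets, of $S_1$. Both results come from one theorem, which turns an isomorphic embedding into $\ell_1(S_1^k)$ into a lower bound for the norm of a game in a tensor product of $2k$-minimal operator systems.
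\end{abstract}

\maketitle

\section{Introduction}

The local theory of commutative $L_1$-spaces has a single model. Every $d$-dimensional subspace of such a space embeds almost isometrically into $\ell_1^N$, and $N$ can be taken of order $d\log d$ \cite{BLM,Ta}. For preduals of von Neumann algebras the natural candidate for a model is the trace class $S_1$. Kirchberg \cite{Ki} proved that the predual of a von Neumann algebra is finitely representable in $S_1$, with constants arbitrarily close to one, exactly when the algebra has the QWEP. He also proved that this holds for all algebras if and only if Connes' embedding problem has a positive answer. See \cite{Oz} for a survey.

Entanglement theory decided this question: Ji, Natarajan, Vidick, Wright and Yuen \cite{JNVWY} answered Connes' problem in the negative. So some finite-dimensional subspace of a predual needs a distortion strictly larger than one to embed into $S_1$. However, Kirchberg's argument recovers the algebraic structure from an isometry, and it gives no information about embeddings of large distortion. To our knowledge it has remained open whether every predual is finitely representable in $S_1$ with \emph{some} constant. Isomorphisms can forget a great deal here. The non-nuclear injective von Neumann algebras with separable predual are all isomorphic to $B(\ell_2)$ as Banach spaces \cite{CS}, and Pisier \cite{Pi} showed that the free group factors are, too.

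A quantitative question arises inside $S_1$ itself. How large must $N$ be for every $d$-dimensional subspace, or every $d$-point subset, of $S_1$ to embed into $S_1^N$ with constant distortion? Naor, Pisier and Schechtman \cite{NPS} proved a polynomial lower bound for subsets. Regev and Vidick \cite{RV}, using ideas from nonlocal games, proved an exponential lower bound when the distortion is $1+d^{-c}$. These results leave room for a polynomial upper bound at constant distortion.

In this paper we settle both problems. We find a II$_1$ factor with separable predual whose predual has subspaces of dimension at most $d$ that need distortion $c(\log d)^{1/6}$ in $S_1$ (Theorem~\ref{main}). We also show that $N$ has no computable upper bound, even if, for subspaces, distortion of order $(\log d)^{1/7}$ is allowed (Theorem~\ref{dimred} and Corollary~\ref{points}).

Our key estimate can be stated in the language of Xhabli \cite{Xh}, who extended the construction of \cite{PTT}; see also \cite{JKPP}. The $k$-minimal structure of an operator system retains only what is seen by maps into $M_k$. It lives in an algebra $C(X,M_k)$, and for matrix algebras its states are those of Schmidt number at most $k$. We show that this link between block size and entanglement survives when the order is discarded and the norm is known only up to a constant. If the span of a perfect strategy for a suitable game embeds isomorphically into $\ell_1(S_1^k)$, then the game can be won with a fixed probability using Schmidt number $2k$.

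Section~\ref{games} constructs the games. The smoothing device used there is Khot's \cite{Kh}. It was combined with the trace norm in \cite{BRS} and with entangled players in \cite{CMPS}. Section~\ref{states} contains the passage from embeddings to states, which is the main new step. Sections~\ref{reduction} and~\ref{finrep} give the two applications. We begin with notation and the results that we quote.

\section{Preliminaries}

We write $S_1^k$ for $M_k$ with the trace norm, and $\ell_1(S_1^k)$ for the $\ell_1$-sum of countably many copies of it. For a finite-dimensional normed space $E$ and a Banach space $Z$, the {\bf distortion} of $E$ in $Z$ is
$$\kappa(E,Z)=\inf\big\{\|w\|\,\|w^{-1}\| : w:E\to Z \text{ injective and real-linear}\big\}.$$
Allowing real-linear maps only strengthens our lower bounds. A Banach space is {\bf crudely finitely representable} in $Z$ if $\kappa(E,Z)$ is bounded over its finite-dimensional subspaces $E$.

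A {\bf tracial algebra} $(M,\tau)$ is a von Neumann algebra with a faithful normal tracial state. Its predual is $L_1(M)$, the completion of $M$ in the norm $\|h\|_1=\tau(|h|)$. For any trace, $\|\cdot\|_2$ is the associated Hilbert--Schmidt norm.

Let $\cl S$ be an operator system, and let $X_k(\cl S)$ be the compact space of unital completely positive maps $\cl S\to M_k$. The {\bf $k$-minimal operator system} $\OMIN_k(\cl S)$ is the space $\cl S$ with the structure induced by the evaluation map $\cl S\to C(X_k(\cl S),M_k)$ \cite{Xh}. A bipartite state is {\bf $k$-separable} if it is a mixture of vector states of Schmidt rank at most $k$.

A {\bf measurement} is a finite family of positive operators with sum $1$. If the sum is at most $1$, we call it a {\bf submeasurement}. A {\bf game} $G$ consists of
\begin{itemize}
\item finite question sets $\cl X,\cl Y$ and a rational probability distribution $\mu$ on $\cl X\times\cl Y$, under which every question has positive probability;
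\item finite nonempty answer sets $A_x$ and $B_y$;
\item a set of accepted quadruples $(x,y,a,b)$.
\end{itemize}
A {\bf strategy} in dimension $k$ consists of measurements $(U^x_a)_a$ and $(V^y_b)_b$ in $M_k$ and a unit vector $\psi\in\bb C^k\otimes\bb C^k$. It wins with probability
$$\bb E_{(x,y)\sim\mu}\sum_{(a,b)\text{ accepted}}\langle (U^x_a\otimes V^y_b)\psi,\psi\rangle .$$
The {\bf entangled value} $\omega^*(G)$ is the supremum of this number over all strategies in all dimensions.

We call $G$ a {\bf projection game} if for each $(x,y)$ in the support of $\mu$ there is a map $\pi_{xy}:A_x\to B_y$ such that $(a,b)$ is accepted exactly when $b=\pi_{xy}(a)$. The game $G^{\otimes r}$ consists of $r$ independent copies of $G$, played at once, all of which must be won.

The first result we quote is the noncommutative little Grothendieck inequality.

\begin{thm}\cite[Appendix]{Ha}\label{GT}
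Let $v$ be a bounded linear map from a C$^*$-algebra into a Hilbert space. There are states $f_1,f_2$ such that $\|v(Z)\|^2\le\|v\|^2\big(f_1(Z^*Z)+f_2(ZZ^*)\big)$ for all $Z$.
\end{thm}

\begin{thm}\cite[Section 12]{JNVWY}\label{RE}
There is an algorithm that assigns to each Turing machine $\tm$ a game with the following properties.
\begin{itemize}
\item[(i)] If $\tm$ halts, there are projective measurements $(p^u_a)_a$ and $(q^{u'}_{a'})_{a'}$ in one matrix algebra, indexed by the questions of the two players, such that for every question pair $(u,u')$ of positive probability all $p^u_a$ commute with all $q^{u'}_{a'}$, and $p^u_aq^{u'}_{a'}=0$ whenever $(a,a')$ is rejected.
\item[(ii)] If $\tm$ does not halt, the entangled value is at most $1/2$.
\end{itemize}
\end{thm}

\noindent{\bf Note:} In \cite{JNVWY}, part (i) appears as the existence of a perfect projective, consistent and commuting strategy. One obtains the form above by restricting such a strategy to the support of its reduced state.

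\begin{thm}\cite{DSV}\label{PR}
For every $\varepsilon\in(0,1)$ there is $\theta<1$ such that every projection game with $\omega^*(G)\le1-\varepsilon$ satisfies $\omega^*(G^{\otimes r})\le\theta^r$ for all $r\in\bb N$.
\end{thm}

Finally, we use Tarski's theorem that the solvability over $\bb R$ of a finite system of polynomial equations and inequalities with rational coefficients is decidable.

\section{The $k$-Minimal Values of a Projection Game}\label{games}

Let $G$ be a projection game. Let $\cl S_A$ be the span of the canonical projections $e^x_a$ in the unital full free product of the algebras $\ell_\infty(A_x)$, $x\in\cl X$. Define $\cl S_B$ and $e^y_b$ in the same way. By Naimark dilation, the elements of $X_k(\cl S_A)$ are exactly the maps $e^x_a\mapsto U^x_a$ given by families of measurements in $M_k$.

\begin{defn}
The {\bf $k$-minimal value} $\omega_k(G)$ is the norm of
$$\bb E_{(x,y)}\sum_{a\in A_x}e^x_a\otimes e^y_{\pi_{xy}(a)}\quad\text{in}\quad\OMIN_k(\cl S_A)\otimes_{\min}\OMIN_k(\cl S_B).$$
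\end{defn}

Related descriptions of finite-dimensional correlations appear in \cite{ART}.

\begin{prop}\label{ksep}
The number $\omega_k(G)$ is the largest winning probability of a strategy in dimension $k$, so $\omega_k(G)\le\omega^*(G)$. Moreover, let $\cl B$ be a finite direct sum of copies of $M_k$, and let $\tr$ be the sum of the usual traces. If $f\in\cl B^+$, $\tr f=1$, and $(U^x_a)_a$, $(V^y_b)_b$ are submeasurements in $\cl B$, then
$$\bb E_{(x,y)}\sum_a\tr\big(U^x_af^{1/2}V^y_{\pi_{xy}(a)}f^{1/2}\big)\le\omega_k(G).$$
\end{prop}

\begin{proof}
The tensor product embeds into $C(X_k(\cl S_A)\times X_k(\cl S_B),M_k\otimes M_k)$, where the element in question is positive. Its norm is therefore attained at a point and a unit vector. This proves the first statement.

For the second, we may enlarge the submeasurements to measurements, since every term is nonnegative. Write $f=\bigoplus_jf_j$ and put $\psi_j=\sum_{p,q}(f_j^{1/2})_{pq}\,e_p\otimes e_q$. For $U,V\in M_k$ we have
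$$\tr(Uf_j^{1/2}Vf_j^{1/2})=\langle(U\otimes V^{\mathsf T})\psi_j,\psi_j\rangle,\qquad\sum_j\|\psi_j\|^2=1 .$$
So the left-hand side is the value of a $k$-separable state. It is a convex combination of winning probabilities in dimension $k$.
\end{proof}

\begin{defn}
A {\bf solution} of $G$ in a tracial algebra $(M,\tau)$ is a family of projections $P^x_a,Q^y_b\in M$ such that
$$\sum_aP^x_a=1\quad\text{and}\quad Q^y_b=\sum_{a:\,\pi_{xy}(a)=b}P^x_a\quad\text{whenever }\mu(x,y)>0 .$$
Its {\bf solution space} is the span of the $P^x_a$ in $L_1(M)$. The dimension of this space is at most the {\bf size} $s(G)=\sum_x|A_x|$. We say that $G$ is {\bf $t$-smooth} if, for every $x$ and all distinct $a,a'\in A_x$,
$$\Pr\big[\pi_{xy}(a)=\pi_{xy}(a')\,\big|\,x\big]\le 1/t .$$
\end{defn}

The next proposition is the standard oracularization of a game.

\begin{prop}\label{base}
There is an algorithm that assigns to each Turing machine $\tm$ a projection game $H_\tm$ with the following properties. If $\tm$ halts, then $H_\tm$ has a solution in a matrix algebra. Otherwise $\omega^*(H_\tm)\le399/400$.
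\end{prop}

\begin{proof}
Start with the game of Theorem~\ref{RE}. If a question pair of positive probability has no accepted answers, then $\tm$ does not halt, and we output a fixed projection game of value $1/2$. Otherwise define $H_\tm$ as follows. Sample $(u,u')$ and send this pair to the first player, who answers with an accepted pair $(a,a')$. With equal probabilities, the second player receives $(1,u)$ and must answer $a$, or receives $(2,u')$ and must answer $a'$. If $\tm$ halts, then
$$P^{(u,u')}_{(a,a')}=p^u_aq^{u'}_{a'},\qquad Q^{(1,u)}_a=p^u_a,\qquad Q^{(2,u')}_{a'}=q^{u'}_{a'}$$
is a solution.

Now suppose that a strategy with vector $\psi$ wins $H_\tm$ with probability $1-\varepsilon$, where $\varepsilon\le1/400$. After dilation its measurements are projective, and we regard them as operators on the tensor product. Let $\alpha^{uu'}_a$ be the projection for the event that the first player's pair begins with $a$. Let $\beta^u_a$ be the second player's projection on question $(1,u)$. Let $\Pi^{uu'}_a$ be the sum of the second player's projections on question $(2,u')$ over those $a'$ for which $(a,a')$ is accepted. Each of the two tests fails with probability at most $2\varepsilon$, so
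$$\bb E\sum_a\|(\alpha^{uu'}_a-\beta^u_a)\psi\|^2\le4\varepsilon,\qquad\bb E\sum_a\|\Pi^{uu'}_a\alpha^{uu'}_a\psi\|^2\ge1-2\varepsilon .$$
Let $u''$ be a copy of $u'$, independent of it given $u$. The triangle inequality gives $\bb E\sum_a\|(\alpha^{uu'}_a-\alpha^{uu''}_a)\psi\|^2\le16\varepsilon$, and hence
$$\bb E\sum_a\|\Pi^{uu'}_a\alpha^{uu''}_a\psi\|^2\ge\big(\sqrt{1-2\varepsilon}-4\sqrt\varepsilon\,\big)^2>\tfrac12 .$$
The left-hand side is a winning probability for the original game, in which the first player uses the measurement $(\bb E[\alpha^{uu''}_a\,|\,u])_a$. Hence $\tm$ halts.
\end{proof}

Given a projection game $H$ and $r,t\in\bb N$, we define a projection game $H^{(r,t)}$, following \cite{Kh}. Sample $rt$ independent question pairs $(x_i,y_i)$ and, independently, a uniformly random $r$-element set $I\subseteq\{1,\dots,rt\}$. The first player receives $(x_i)_i$ and answers $(a_i)_i$. The second player receives $I$, $(y_i)_{i\in I}$ and $(x_i)_{i\notin I}$, and must answer $\pi_{x_iy_i}(a_i)$ for $i\in I$ and $a_i$ for $i\notin I$.

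\medskip
\noindent{\bf Properties of the games $H^{(r,t)}$:}

\smallskip
\noindent(1) $H^{(r,t)}$ is $t$-smooth. Two answers that differ in coordinate $i$ can have the same image only if $i\in I$, which has probability $1/t$.

\smallskip
\noindent(2) $\omega^*(H^{(r,t)})\le\omega^*(H^{\otimes r})$. Indeed, fix $I$ and $(x_i)_{i\notin I}$, and discard the answers outside $I$. This gives a strategy for $H^{\otimes r}$ that wins whenever the given one does.

\smallskip
\noindent(3) A solution of $H$ in $M$ gives a solution of $H^{(r,t)}$ in $M^{\otimes rt}$, by taking tensor products of the projections.

\smallskip
\noindent(4) $s(H^{(r,t)})=s(H)^{rt}$.

\medskip
Let $\theta$ be given by Theorem~\ref{PR} for $\varepsilon=1/400$, and fix an integer $C_0\ge1$ with $\theta^{C_0}<2^{-2^{16}}$. For $\lambda\in\bb N$ set
$$c(\lambda)=2^{-2^{16}\lambda^4},\qquad G_{\tm,\lambda}=H_\tm^{(C_0\lambda^4,\,16\lambda^2)} .$$
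The properties above give the following.

\begin{cor}\label{family}
The game $G_{\tm,\lambda}$ is computable from $\tm$ and $\lambda$. It is $16\lambda^2$-smooth and has size $s(H_\tm)^{16C_0\lambda^6}$. If $\tm$ does not halt, then $\omega^*(G_{\tm,\lambda})<c(\lambda)$.
\end{cor}

\section{The $k$-Separable States Induced by an Embedding}\label{states}

Theorem~\ref{GT} leads to lower bounds on quantities of the form $\tr(fV^2)$. A strategy requires a lower bound on $\tr(Vf^{1/2}Vf^{1/2})$, which can be much smaller. The next lemma shows that an additional bound in trace norm closes this gap, independently of the dimension. It serves as an elementary substitute for interpolation of weighted noncommutative $L_p$-spaces (compare \cite{RX}).

\begin{lemma}\label{sym}
Let $\cl M$ be a finite-dimensional C$^*$-algebra with a faithful positive trace $\Tr$. Let $\rho\in\cl M^+$, and let $\Omega\in\cl M_{sa}$ satisfy
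$$\Tr|\Omega|\le1,\qquad|\Tr(Z\Omega)|\le2\Tr(\rho Z^2)^{1/2}\quad\text{for all }Z\in\cl M_{sa}.$$
Suppose that $0\le V\le1$ and $|\Tr(V\Omega)|\ge\gamma>0$. Then for every integer $J\ge128/\gamma^2$,
$$\Tr\big(V\rho^{1/2}V\rho^{1/2}\big)\ge2^{-J-10}\gamma^4 .$$
\end{lemma}

\begin{proof}
Put $\eta=\gamma/8\le1$. For $L>0$ let $e_L$ be the support projection of $(|\Omega|-L\rho)_+$, and let $g(L)=\Tr(|\Omega|-L\rho)_+$. Since $g(L)$ is the maximum of $\Tr\big(e(|\Omega|-L\rho)\big)$ over all projections $e$, we have $0\le g\le1$ and
$$g(L/2)\ge\Tr\big(e_L(|\Omega|-\tfrac L2\rho)\big)=g(L)+\tfrac L2\Tr(e_L\rho).$$
Sum this inequality over $L=2,4,\dots,2^J$. For one of these values of $L$, the projection $e=e_L$ satisfies
\begin{equation}\label{scale}
L\Tr(e\rho)\le2/J\le\eta^2 .
\end{equation}

Put $e'=1-e$. Then $e'|\Omega|e'\le Le'\rho e'$, so there is a contraction $K\in\cl M$ with $e'|\Omega|^{1/2}=\sqrt L\,e'\rho^{1/2}K$. Set $R=\sqrt L\,\rho^{1/2}K$. By \eqref{scale},
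\begin{equation}\label{close}
\big\|R-e'|\Omega|^{1/2}\big\|_2=\sqrt L\,\|e\rho^{1/2}K\|_2\le\eta,\qquad\text{and so}\quad\|R\|_2\le2 .
\end{equation}

Next, split $V=eVe+Ve'+e'Ve$. Since $(eVe)^2\le e$, the hypothesis on $\Omega$ and \eqref{scale} give $|\Tr(eVe\Omega)|\le2\eta$. Write $\Omega=|\Omega|^{1/2}\operatorname{sgn}(\Omega)|\Omega|^{1/2}$. By the Cauchy--Schwarz inequality, both $|\Tr(Ve'\Omega)|$ and $|\Tr(e'Ve\Omega)|=|\Tr(eVe'\Omega)|$ are at most $\|Ve'|\Omega|^{1/2}\|_2$. Using \eqref{close} we obtain
$$\gamma\le2\eta+2\big\|Ve'|\Omega|^{1/2}\big\|_2\le4\eta+2\|VR\|_2 .$$
Hence $\|VR\|_2\ge\gamma/4$.

The form $[Z,Z']=\Tr(Z\rho^{1/2}Z'\rho^{1/2})$ is symmetric and positive semidefinite on $\cl M_{sa}$. Since $0\le KK^*\le1$,
$$[KK^*,KK^*]\le\Tr(\rho^{1/2}KK^*\rho^{1/2})=\|R\|_2^2/L\le4/L .$$
Since also $V^2\le V$, it follows that
$$\gamma^2/16\le\Tr(VRR^*)=L\,[V,KK^*]\le2\sqrt L\,[V,V]^{1/2}.$$
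Thus $[V,V]\ge\gamma^4/(1024L)$, and $L\le2^J$.
\end{proof}

In the next proof, measurements are extracted from an embedding by cutting off the small spectral values of certain Fourier coefficients. This is a noncommutative relative of Dor's theorem \cite{Do}, by which functions equivalent to the unit vector basis of $\ell_1^n$ in $L_1$ have large parts on disjoint sets.

\begin{thm}\label{key}
Let $\lambda,k\in\bb N$, let $G$ be a $16\lambda^2$-smooth projection game, and let $E\subseteq L_1(M,\tau)$ be a solution space of $G$. If $\kappa(E,\ell_1(S_1^k))<\lambda$, then $\omega_{2k}(G)\ge c(\lambda)$.
\end{thm}

\begin{proof}
Since $E$ is finite-dimensional, it has an embedding $w$ of distortion at most $\lambda$ that uses only finitely many blocks. Replace each block $z$ of $w(h)$ by $\frac12\left[\begin{smallmatrix}0&z\\z^*&0\end{smallmatrix}\right]$, which has the same trace norm, and rescale. We obtain a finite direct sum $\cl B$ of copies of $M_{2k}$ and a real-linear map $W:E_{sa}\to\cl B_{sa}$ with
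$$\|h\|_1\le\tr|W(h)|\le\lambda\|h\|_1\qquad(h\in E_{sa}).$$

\noindent(1) \emph{Operators for the first player.} Fix $x$, and let $\sigma\in\{\pm1\}^{A_x}$. The functional $W(h)\mapsto\sum_a\sigma_a\tau(P^x_ah)$ has norm at most one for the trace norm. By the real Hahn--Banach theorem it is represented by a contraction $Z_\sigma\in\cl B_{sa}$. Put $C^x_a=\bb E_\sigma[\sigma_aZ_\sigma]$, with $\sigma$ uniformly distributed. By orthogonality of the signs and Parseval's identity,
$$\tr\big(C^x_aW(h)\big)=\tau(P^x_ah),\qquad\sum_a(C^x_a)^2\le\bb E_\sigma Z_\sigma^2\le1 .$$
Let $D^x_a$ be obtained from $C^x_a$ by replacing the eigenvalues of modulus at most $1/(4\lambda)$ by zero. Then $\|C^x_a-D^x_a\|\le1/(4\lambda)$ and $|D^x_a|\le4\lambda(C^x_a)^2$, so
\begin{equation}\label{sumD}
\sum_a|D^x_a|\le4\lambda .
\end{equation}
We have $\sum_a\tr|W(P^x_a)|\le\lambda\sum_a\tau(P^x_a)=\lambda$. Therefore
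\begin{equation}\label{diag}
\sum_a\tr\big(D^x_aW(P^x_a)\big)\ge\sum_a\tau(P^x_a)-\frac14=\frac34 .
\end{equation}
For self-adjoint $Z,Z'$ we have $|\tr(ZZ')|\le\tr(|Z||Z'|)$, as one sees by taking positive and negative parts. So \eqref{sumD} also gives
\begin{equation}\label{off}
\sum_{a,a'}\big|\tr\big(D^x_aW(P^x_{a'})\big)\big|\le4\lambda^2 .
\end{equation}

\noindent(2) \emph{The submeasurements.} By the relations of a solution and the linearity of $W$,
$$\sum_a\tr\big(D^x_aW(Q^y_{\pi_{xy}(a)})\big)=\sum_{a,a':\,\pi_{xy}(a)=\pi_{xy}(a')}\tr\big(D^x_aW(P^x_{a'})\big).$$
Average over $y$ given $x$. The terms with $a=a'$ contribute at least $3/4$ by \eqref{diag}. By smoothness and \eqref{off}, the other terms contribute at most $4\lambda^2/(16\lambda^2)=1/4$ in modulus. Hence
$$\bb E_{(x,y)}\sum_a\tr\big(D^x_aW(Q^y_{\pi_{xy}(a)})\big)\ge\frac12 .$$
Write $D^x_a=(D^x_a)_+-(D^x_a)_-$. For one of the two signs, the same for all $x$ and $a$, the operators $U^x_a=(D^x_a)_\pm/(4\lambda)$ satisfy
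\begin{equation}\label{corr}
\Big|\bb E_y\sum_b\tr\big(V^y_bW(Q^y_b)\big)\Big|\ge\frac1{16\lambda},\quad\text{where }V^y_b=\bb E\Big[\sum_{a:\,\pi_{xy}(a)=b}U^x_a\,\Big|\,y\Big].
\end{equation}
By \eqref{sumD}, each $(U^x_a)_a$ is a submeasurement, and hence so is each $(V^y_b)_b$. This averaging of one player's operators to obtain those of the other is also used in \cite{DSV}.

\smallskip
\noindent(3) \emph{The state.} Give $E_{sa}$ the inner product $\tau(hh')$. Define $v:\cl B_{sa}\to E_{sa}$ by $\tau(v(Z)h)=\tr(ZW(h))$. Since $\|h\|_1\le\|h\|_2$, we have $\|v(Z)\|_2\le\lambda\|Z\|$. The complex-linear extension of $v$ to $\cl B$ therefore has norm at most $\sqrt2\lambda$. Apply Theorem~\ref{GT}, and let $f\in\cl B^+$ be the density of the state $(f_1+f_2)/2$. Then
\begin{equation}\label{dom}
|\tr(ZW(h))|\le2\lambda\,\tr(fZ^2)^{1/2}\|h\|_2\qquad(Z\in\cl B_{sa},\ h\in E_{sa}).
\end{equation}

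\noindent(4) \emph{The value.} Let $\cl M=\bigoplus_{y,b}\cl B$, with the trace $\Tr\big(\bigoplus Z^y_b\big)=\bb E_y\sum_b\tr Z^y_b$. Put
$$\Omega=\lambda^{-1}\bigoplus W(Q^y_b),\qquad\rho=\bigoplus f,\qquad V=\bigoplus V^y_b .$$
For each $y$ we have $\sum_b\|Q^y_b\|_1=\sum_b\|Q^y_b\|_2^2=1$. Hence $\Tr|\Omega|\le1$, and \eqref{dom} with the Cauchy--Schwarz inequality gives $|\Tr(Z\Omega)|\le2\Tr(\rho Z^2)^{1/2}$ for $Z\in\cl M_{sa}$. By \eqref{corr}, Lemma~\ref{sym} applies with $\gamma=1/(16\lambda^2)$ and $J=2^{15}\lambda^4$. It gives
$$\bb E_y\sum_b\tr\big(V^y_bf^{1/2}V^y_bf^{1/2}\big)\ge2^{-J-26}\lambda^{-8}\ge2^{-2J}=c(\lambda).$$
If we expand the first factor $V^y_b$, the left-hand side becomes
$$\bb E_{(x,y)}\sum_a\tr\big(U^x_af^{1/2}V^y_{\pi_{xy}(a)}f^{1/2}\big).$$
This is at most $\omega_{2k}(G)$ by Proposition~\ref{ksep}.
\end{proof}

\begin{cor}\label{traceclass}
Let $\lambda\in\bb N$, and let $G$ be a $16\lambda^2$-smooth projection game with $\omega^*(G)<c(\lambda)$. Then every solution space $E$ of $G$ satisfies $\kappa(E,S_1)\ge\lambda$.
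\end{cor}

\begin{proof}
Suppose that $\kappa(E,S_1)<\lambda$. Compressing to a large corner gives $\kappa(E,S_1^k)<\lambda$ for some $k$. By Theorem~\ref{key}, $\omega^*(G)\ge\omega_{2k}(G)\ge c(\lambda)$, a contradiction.
\end{proof}

\section{The Dimension Reduction Problem}\label{reduction}

For each $d$ and each $\lambda>1$ there is a finite $N$ such that all $d$-dimensional subspaces of $S_1$ embed into $S_1^N$ with distortion $\lambda$. This follows from the compactness of the Banach--Mazur compactum. We now show that this argument has no effective replacement, even if any number of blocks of size $N$ may be used.

\begin{thm}\label{dimred}
Let $K\ge1$, and let $N:\bb N\to\bb N$ be a computable function. Then there are $d\in\bb N$ and a $d$-dimensional subspace $E\subseteq S_1$ such that
$$\kappa\big(E,\ell_1(S_1^{N(d)})\big)>K\big(\log_2(2d)\big)^{1/7}.$$
In particular, the same lower bound holds for embeddings into $S_1^{N(d)}$.
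\end{thm}

\begin{proof}
Suppose not. We may assume that $K$ is an integer and that $N$ is nondecreasing. Given a Turing machine $\tm$, compute
$$s=s(H_\tm),\qquad\lambda=16C_0K^7s+1,\qquad D=s^{16C_0\lambda^6},\qquad k=N(D).$$
Since $\log_2(2s)\le s$, we have $K^7\log_2(2D)\le16C_0K^7s\lambda^6<\lambda^7$.

If $\tm$ halts, then $G_{\tm,\lambda}$ has a solution in a matrix algebra, by Proposition~\ref{base} and property (3). Its solution space $E$ is isometric to a subspace of $S_1$ and has dimension at most $D$. Our assumption gives $\kappa(E,\ell_1(S_1^k))<\lambda$, so $\omega_{2k}(G_{\tm,\lambda})\ge c(\lambda)$ by Theorem~\ref{key}. If $\tm$ does not halt, then $\omega_{2k}(G_{\tm,\lambda})<c(\lambda)$ by Corollary~\ref{family}.

By Proposition~\ref{ksep}, the inequality $\omega_{2k}(G_{\tm,\lambda})\ge c(\lambda)$ says that an explicit finite system of rational polynomial equations and inequalities has a real solution. Tarski's theorem would therefore decide whether $\tm$ halts, which is impossible.
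\end{proof}

\begin{cor}\label{points}
Let $\lambda\ge1$, and let $N:\bb N\to\bb N$ be computable. Then for some $n$ there is an $n$-point subset of $S_1$ that has no bi-Lipschitz embedding of distortion at most $\lambda$ into $\ell_1(S_1^{N(n)})$.
\end{cor}

\begin{proof}
We use Bourgain's discretization theorem \cite{GNS} in the following form. There is a computable sequence of rationals $\delta_m\in(0,1)$ such that, if $E$ has real dimension $m$, $Z$ is an infinite-dimensional Banach space, and a $\delta_m$-net of the unit ball of $E$ embeds into $Z$ with bi-Lipschitz distortion at most $\lambda$, then $\kappa(E,Z)\le2\lambda$. Such a net has at most $(3/\delta_m)^m$ points.

Suppose that the corollary fails for $N$, which we may take nondecreasing. Then every $d$-dimensional subspace of $S_1$ has distortion at most $2\lambda$ in $\ell_1(S_1^{N'(d)})$, where $N'(d)=N(\lceil(3/\delta_{2d})^{2d}\rceil)$. This contradicts Theorem~\ref{dimred}.
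\end{proof}

\section{The Isomorphic Finite Representability Problem}\label{finrep}

It remains to find a game that has a solution although its entangled value is less than one. We use the known argument that leads from undecidability to the failure of Connes' embedding problem \cite{FNT,JNVWY}, with a tracial form of the hierarchy of \cite{NPA}.

\begin{prop}\label{exist}
There is a Turing machine $\tm$ that does not halt and for which $H_\tm$ has a solution in a tracial algebra with separable predual.
\end{prop}

\begin{proof}
Consider noncommutative polynomials in self-adjoint variables $P^x_a,Q^y_b$. Let $\cl R$ be the finite set of polynomials whose vanishing says that the variables are projections forming a solution of $H_\tm$. For $\ell\in\bb N$, the $\ell$-th test asks for a hermitian linear functional $\phi$ on the polynomials of degree at most $2\ell$ such that
$$\phi(1)=1,\quad|\phi(w)|\le1,\quad\phi(ww')=\phi(w'w),\quad\phi(wrw')=0,\quad\phi(p^*p)\ge0 .$$
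Here $w,w'$ range over words, $r$ over $\cl R$ and $p$ over polynomials, as far as the degrees permit. The last condition is the positivity of a finite matrix, so each test is decidable by Tarski's theorem.

If $H_\tm$ has a solution, its trace passes every test. Conversely, if every test is passed, a pointwise cluster point of the functionals is a tracial state that vanishes on the ideal generated by $\cl R$. In its GNS representation the variables act as projections. They form a solution in the von Neumann algebra that they generate, which is tracial and has separable predual.

Suppose that the proposition is false. Then every non-halting machine fails some test, while every halting machine passes all of them. Running the machine and the tests in parallel would decide the halting problem.
\end{proof}

\begin{thm}\label{main}
There are a II$_1$ factor $M$ with separable predual and a constant $c>0$ with the following properties.
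\begin{itemize}
\item[(i)] For every $d\ge2$, the predual $M_*$ has a subspace $E$ of dimension at most $d$ with $\kappa(E,S_1)\ge c(\log d)^{1/6}$. In particular, $M_*$ is not crudely finitely representable in $S_1$.
\item[(ii)] If $\cl A$ is a C$^*$-algebra with the QWEP, then $M_*$ is not isomorphic to a subspace of $\cl A^*$.
\item[(iii)] There is no bounded linear surjection from a C$^*$-algebra with the QWEP onto $M$. In particular, as a Banach space $M$ is not isomorphic to a complemented subspace of any $B(\cl H)$, nor to the hyperfinite II$_1$ factor, nor to a free group factor.
\end{itemize}
\end{thm}

\begin{proof}
Let $\tm$ be as in Proposition~\ref{exist}, with a solution of $H_\tm$ in $M_0$. Every tracial algebra with separable predual embeds, preserving the trace, into a II$_1$ factor with separable predual. Let $M$ be such a factor for the infinite tensor power of $M_0$. Then $M_*=L_1(M)$ contains $L_1(M_0^{\otimes n})$ isometrically for every $n$.

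Put $s=s(H_\tm)$. By property (3), for every $\lambda\in\bb N$ the game $G_{\tm,\lambda}$ has a solution space $E_\lambda\subseteq M_*$. Corollaries~\ref{family} and~\ref{traceclass} give
$$\dim E_\lambda\le s^{16C_0\lambda^6},\qquad\kappa(E_\lambda,S_1)\ge\lambda .$$
Taking the largest $\lambda$ with $(2s)^{16C_0\lambda^6}\le d$ proves (i) for large $d$. The remaining values are covered by decreasing $c$, since distortions are at least one.

If $\cl A$ has the QWEP, then so does $\cl A^{**}$, and its predual $\cl A^*$ is finitely representable in $S_1$ by Kirchberg's theorem \cite{Ki,Oz}. Hence (i) implies (ii).

The adjoint of a bounded surjection $\cl A\to M$ is an isomorphic embedding of $M^*$, and so of $M_*$, into $\cl A^*$. Hence (ii) implies the first statement of (iii). The second follows because $B(\cl H)$, the hyperfinite II$_1$ factor and the free group factors have the QWEP.
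\end{proof}

\begin{cor}
The full group C$^*$-algebra $C^*(\bb F_\infty)$ is not isomorphic, as a Banach space, to a quotient of a C$^*$-algebra with the QWEP.
\end{cor}

\begin{proof}
The factor $M$ has a weak$^*$-dense separable unital C$^*$-subalgebra, which is a quotient of $C^*(\bb F_\infty)$. So $M_*$ embeds isometrically into $C^*(\bb F_\infty)^*$. A bounded surjection $\cl A\to C^*(\bb F_\infty)$ would then embed $M_*$ isomorphically into $\cl A^*$, which Theorem~\ref{main}(ii) excludes when $\cl A$ has the QWEP.
\end{proof}

\begin{remark}
We have not tried to optimize the exponents $1/6$ and $1/7$. The proof of Theorem~\ref{key} uses the duality between the trace norm and the operator norm, and we make no claim about noncommutative $L_p$-spaces for $p>1$.
\end{remark}

\end{document}
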